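\documentclass[11pt,leqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf E}
\newcommand{\Var}{\operatorname{\mathbf{Var}}}
\newcommand{\TV}{\mathbf{TV}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Sp}{\mathbb S}
\newcommand{\cS}{\mathcal S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}

\title[Fluctuations of non-Abelian quantum Hall states]
{Gaussian fluctuations and geometric response\\
of the Moore--Read and Read--Rezayi states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the particle density in the Read--Rezayi quantum Hall states, a
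family that contains the Moore--Read Pfaffian state. We work on the sphere,
with an arbitrary smooth metric and an arbitrary smooth positive magnetic
field. For every state of the family, we prove that smooth linear statistics
are asymptotically Gaussian in total variation, at a polynomial rate and
without normalization. The variance obeys the Stillinger--Lovett sum rule and
the mean obeys the Wen--Zee formula. We also determine how the norm of the
wave function depends on the geometry, with a power saving below the order of
the number of particles. No screening hypothesis or spectral gap is used.
The main step is a locality property of parafermion correlators: after a few
points are deleted, they factorize across a circle at a small cost.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and statement of the results}

\subsection{Overview}

Fix integers $k\ge1$ and $q\ge0$, and let $N$ be a multiple of $k$. The
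\emph{Read--Rezayi wave function} \cite{RR}, in the form found in \cite{CGT}, is
\begin{equation}\label{eq:RR}
\Psi_N:=P\,\Delta^q,\qquad \Delta:=\prod_{i<j}(z_i-z_j),\qquad
P:=\sum_{c}\ \prod_{i<j,\ c_i=c_j}(z_i-z_j)^2 .
\end{equation}
The sum is over the colourings $c:\{1,\dots,N\}\to\{1,\dots,k\}$ that use each
colour $N/k$ times. For $k=1$ this is Laughlin's state. For $k=2$ it is a
multiple of the Moore--Read state $\operatorname{Pf}(\frac1{z_i-z_j})\Delta^{q+1}$
of \cite{MR}. The case $(k,q)=(3,1)$ is the model state for Fibonacci anyons.

Draw $N$ points on the sphere with density proportional to $|\Psi_N|^2$, and
consider the \emph{linear statistics} $X_N(f):=\sum_i f(z_i)$. We prove the
following for all $k$ and $q$, and for every smooth geometry.
\begin{itemize}
\item (Theorem \ref{th:clt}) After an explicit centering, $X_N(f)$ converges in
total variation to an explicit Gaussian variable, at a polynomial rate.
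\item (Theorem \ref{th:norm}) The dependence of $\log\|\Psi_N\|^2$ on the
geometry is explicit up to an error $O(N^{1-c_0})$.
\end{itemize}

\subsection{Motivations}

\subsubsection{Screening in non-Abelian states}
For $k=1$, the density $|\Psi_N|^2$ is the Boltzmann weight of a
two-dimensional Coulomb gas, and the properties of Laughlin's state are
traditionally deduced from screening in that gas. For $k\ge2$ the weight
carries an extra many-body factor, which is a sum of exponentially many complex
terms. The large-scale theory of these states is usually derived from the
\emph{generalized screening hypothesis} \cite{Read,DRR}. For the Moore--Read
state there is a mapping to a plasma \cite{BGN}, but screening is still
singled out as an open question in \cite{ST}. The basic prediction for the
charge is that its long-wavelength fluctuations are those of a perfectly
screening plasma. Our first aim is to prove this prediction.

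\subsubsection{Response to curvature}
Wen and Zee \cite{WZ} predicted that a quantum Hall fluid accumulates charge in
proportion to the Gaussian curvature. The coefficient is the one that governs
the Hall viscosity \cite{Read}. The integral of this relation over the sphere
only counts the degree of $\Psi_N$. Its local form is a statement about the
state itself, and our second aim is to establish it.

\subsection{Statement of the main results}

\subsubsection{Setting and notation}
Put
\[
\beta:=q+\tfrac2k,\qquad \nu:=\tfrac1\beta,\qquad \cS:=q+2,\qquad M:=\beta N-\cS .
\]
Here $\nu$ is the filling fraction, $\cS$ is the shift, and $M$ is the degree
of $\Psi_N$ in each variable.

Let $\Sp=\mathbb C\cup\{\infty\}$, let $dA$ be Lebesgue measure, and write
$dd^cf:=\partial\bar\partial f\,dA/\pi$. Set $\varphi_0:=\log(1+|z|^2)$ and
$\mu_0:=dd^c\varphi_0$. A \emph{background} is a pair $(\varphi,v)$, where
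$\varphi=\varphi_0+u$ with $u\in C^\infty(\Sp)$ real, and where
\[
\mu:=dd^c\varphi=\rho\,dA/\pi\qquad\text{and}\qquad v=a\,dA/\pi
\]
are smooth positive area forms on $\Sp$. The form $\mu$ has mass one,
$2\pi M\mu$ is the magnetic field, and $v$ is the area form of the metric. The
law of the particles is
\begin{equation}\label{eq:law}
\frac1{Z_N(\varphi,v)}\,|\Psi_N|^2\prod_{i=1}^Ne^{-M\varphi(z_i)}\,v(dz_i).
\end{equation}

Write $r:=d\mu/d\mu_0$ and $\Ric v:=-dd^c\log a$. Thus $\Ric v=K_vv/2\pi$, with
$K_v$ the Gaussian curvature. For real $f\in C^\infty(\Sp)$ define
\[
m_N(f):=\nu\int f\,d\Big(M\mu+\Ric v+\frac q2\Ric\mu\Big),\qquad
\sigma_f^2:=\frac\nu{4\pi}\int|\nabla f|^2dA .
\]
A family of data is \emph{bounded} if $u$, $\log r$, $\log(dv/d\mu_0)$ and $f$
stay in bounded subsets of $C^\infty(\Sp)$. Constants $C$ may depend on $k$,
$q$ and such a family, and $N$ is always large. We write $\mathcal N$ for a
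standard Gaussian variable.

\subsubsection{Central limit theorem}

\begin{theorem}\label{th:clt}
There is an absolute constant $c>0$ with the following property. For all
$k\ge1$, $q\ge0$, every background and every non-constant real
$f\in C^\infty(\Sp)$, there is $C$ such that
\[
|\E X_N(f)-m_N(f)|+|\Var X_N(f)-\sigma_f^2|
+\TV\big(X_N(f)-m_N(f),\,\sigma_f\mathcal N\big)\le CN^{-c}.
\]
\end{theorem}

By linearity in $f$, the potential of the centred charge converges to a
Gaussian free field in the sense of finite-dimensional distributions. On the
round sphere, taking for $f$ a spherical harmonic gives the Stillinger--Lovett
sum rule: the structure factor at the corresponding wave number $p$ is
asymptotic to $p^2/2$, in units of the magnetic length. For a constant field,
that is $v=\mu$, the mean density is $\nu M+\nu\cS K_v/4\pi+o(1)$ in the sense
of distributions. This is the Wen--Zee formula.

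\subsubsection{Expansion of the norm}
To a background we attach the smooth function
\[
G:=\log\frac{dv}{d\mu}+\frac\cS2\log r+\cS u .
\]

\begin{theorem}\label{th:norm}
There is an absolute constant $c_0\in(0,\frac14)$ such that, uniformly on
bounded families,
\[
\log\frac{Z_N(\varphi,v)}{Z_N(\varphi_0,\mu_0)}
=-\frac{\beta N^2}2\int u\,d(\mu+\mu_0)+N\int G\,d\mu+O(N^{1-c_0}).
\]
\end{theorem}

For $v=\mu$ the main terms are a combination of the Aubin--Yau and Mabuchi
functionals. We have not tried to optimize $c$ and $c_0$. Both theorems concern
macroscopic scales, and we do not prove exponential decay of correlations or
non-Abelian braiding.

\subsection{Comparison with existing results}

\subsubsection{Coulomb gases}
For the planar Coulomb gas at any temperature, the central limit theorem is due
to Lebl\'e and Serfaty \cite{LS} and to Bauerschmidt, Bourgade, Nikula and Yau
\cite{BBNY}. Free energy expansions with a power saving are proved in
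\cite{BBNY,Ser}. These works cover the planar analogue of the case $k=1$, and
they also reach mesoscopic scales. They use the pairwise form of the
interaction, which is lost when $k\ge2$.

\subsubsection{Non-Abelian states}
The generating functional, density and structure factor of the Pfaffian state
were derived by path integrals in \cite{DK}, following \cite{CLW,FK} for
Laughlin's state. The structure factors of the Read--Rezayi series were studied
by physical arguments in \cite{NSW} and numerically in \cite{HM}. These works
also predict terms of higher order than ours.

Spectral gaps were recently proved for the parent Hamiltonians of the Laughlin
state at filling $1/3$ \cite{OAI,SK} and of the bosonic Moore--Read state
$(k,q)=(2,0)$ \cite{ST}. The last paper also announces a planar gap for
$(k,q)=(2,1)$. In a homogeneous geometry, a gap leads to the limiting variance
by the argument of \cite{GMP}. We know of no such gap for $k\ge3$. To our
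knowledge, Theorems \ref{th:clt} and \ref{th:norm} are new for every $k\ge2$.

\subsection{Outline of the proofs and plan of the paper}

\subsubsection{Stein's method}
In Section \ref{sec:stein} we write a centred linear statistic as a divergence
plus a remainder, and apply the total variation bound with remainder of Angst,
Herry, Malicet and Poly \cite[Thm.~2.1]{AHMP}. Since $\Psi_N$ is holomorphic,
the mean square of the remainder can be computed from the variance of the
statistic. This is a form of the Landau level splitting of \cite{GMP}.

\subsubsection{Locality}
The density is a Coulomb weight times the squared modulus of a parafermion
correlator. Section \ref{sec:local} shows that this correlator can be cut along
circles and glued back. The key fact is that a state of level $L$ in the
parafermion module can be brought to the vacuum by $O(L^{2/3})$ field modes,
with a polynomial loss per mode.

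\subsubsection{Completion of the proofs}
In Section \ref{sec:proofs} we first deduce Theorem \ref{th:clt} from Theorem
\ref{th:norm}. Obtaining fluctuations by comparing partition functions is the
strategy of \cite{LS,BBNY,Ser}. We then prove Theorem \ref{th:norm} by cutting
a configuration into small discs and moving them to another background. The
Coulomb part is handled by a version of the screening construction of
\cite{SS}. The packing by discs and the average over their rotations come from
Lieb and Lebowitz \cite{LL}.

\section{Stein's method for holomorphic densities}\label{sec:stein}

In this section, $\Psi_N$ in \eqref{eq:law} may be any non-zero polynomial
$\Psi$ of degree at most $M$ in each variable. For real $f\in C^\infty(\Sp)$ set
\[
X:=X_N(f)-\E X_N(f),\qquad \gamma:=|\partial f|^2/\rho,\qquad
\Gamma:=X_N(\gamma)/M .
\]
The function $\gamma$ is smooth on $\Sp$, and
$\int\gamma\,d\mu=-\int f\,dd^cf=\frac1{4\pi}\int|\nabla f|^2dA$.

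\begin{theorem}\label{th:stein}
There is $C$, uniform on bounded families, such that
$D:=\Var X-\E\Gamma+CN/M^2$ is non-negative and, for all $\sigma>0$,
\[
\TV(X,\sigma\mathcal N)\le\frac2{\sigma^2}\E|\Gamma-\sigma^2|+\frac2\sigma\sqrt D .
\]
\end{theorem}

\begin{proof}
Let $W:=M\varphi-\log a$. For a smooth vector field $\xi\partial_z$ on $\Sp$,
consider the operators
\[
T_\xi:=-\sum_i\big(\xi(z_i)\partial_i+(\partial\xi-\xi\partial W)(z_i)\big),
\qquad T_\xi^*=\sum_i\bar\xi(z_i)\bar\partial_i .
\]
They act on smooth sections of $\mathcal O(M)$ in each variable. By Stokes'
formula they are adjoint for the weight $\prod_ie^{-W(z_i)}$.

Put $Y:=T_\xi\Psi/\Psi$. Since $\Psi$ is holomorphic, every $F\in C^1(\Sp^N)$
satisfies
\begin{equation}\label{eq:ward}
\E[YF]=\E\sum_i\xi(z_i)\partial_iF .
\end{equation}
Differentiating gives
\[
T_\xi^*T_\xi\Psi=X_N\big(|\xi|^2\partial\bar\partial W+|\bar\partial\xi|^2\big)\Psi
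+T_{\xi'}\Psi,\qquad \xi':=\bar\xi\,\bar\partial\xi .
\]
The last term is orthogonal to $\Psi$, so
$\E|Y|^2=\E X_N(|\xi|^2\partial\bar\partial W+|\bar\partial\xi|^2)$.

Choose $\xi:=\bar\partial f/(M\rho)$. Then $\E|Y|^2=\E\Gamma+O(N/M^2)$, and
\eqref{eq:ward} gives $\E[YX]=\E\Gamma$. Therefore
\[
\E|X-Y|^2=\Var X-\E\Gamma+O(N/M^2)\le D .
\]
For $\chi\in C^1(\mathbb R)$, \eqref{eq:ward} also gives
$\E[Y\chi(X)]=\E[\Gamma\chi'(X)]$. Hence, as in \cite{AHMP},
\[
\E[\sigma^2\chi'(X)-X\chi(X)]=\E[(\sigma^2-\Gamma)\chi'(X)]-\E[(X-Y)\chi(X)].
\]
By Stein's bound \cite[Thm.~3.3.1]{NP}, $\TV(X,\sigma\mathcal N)$ is at most
the supremum of the left side over $\|\chi\|_\infty\le\sqrt{\pi/2}/\sigma$ and
$\|\chi'\|_\infty\le2/\sigma^2$.
\end{proof}

\section{Locality of parafermion correlators}\label{sec:local}

\subsection{Notation}
We extend \eqref{eq:RR} to a family $Y$ of points $y_i\in\mathbb C$ with signs
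$e_i=\pm1$. A colouring is \emph{balanced} if $\sum_{c_i=a}e_i$ does not depend
on the colour $a$. Set
\[
P(Y):=\sum_{c\text{ balanced}}\ \prod_{i<j,\ c_i=c_j}(y_i-y_j)^{2e_ie_j},\qquad
\Phi(Y):=|P(Y)|\prod_{i<j}|y_i-y_j|^{-2e_ie_j/k}.
\]
Points are positive unless stated otherwise, and $\Phi(\emptyset)=1$. In $P$,
points of equal sign may coincide, in which case only colourings that give them
different colours contribute. In particular, $k-1$ coinciding points single out
the missing colour, so that
\begin{equation}\label{eq:fusion}
P\big(Y\cup(w,e)^{k-1}\big)=(k-1)!\,P\big(Y\cup(w,-e)\big)\prod_i(w-y_i)^{2ee_i}.
\end{equation}

For $K\ge3$, a set is \emph{$K$-regular} if it has at most $K$ points, all of
modulus at most $K$, at mutual distances at least $1/K$. Put $h:=1-1/k$. In
this section constants depend only on $k$. For $k=1$ we have $\Phi\equiv1$, and
Lemmas \ref{lem:remove}, \ref{lem:glue} and Proposition \ref{prop:cut} are
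trivial. We therefore assume $k\ge2$.

\subsection{Removing a point}
We use the Ohsawa--Takegoshi theorem \cite{OT} in one variable: if $U$ is
subharmonic on $\mathbb C$ and $U(x)>-\infty$, there is an entire function $Q$
with
\begin{equation}\label{eq:OT}
Q(x)=e^{U(x)},\qquad \int|Q|^2e^{-2U}(1+|w-x|^2)^{-2}dA(w)\le C,
\end{equation}
where $C$ is absolute.

\begin{lemma}\label{lem:remove}
Let $A$ be $K$-regular with $kn$ points, and let $x\in A$. There is
$Z\subset A$ with $x\in Z$, $|Z|=k$ and $\Phi(A)\le K^C\Phi(A\setminus Z)$. In
particular $\Phi(A)\le K^{C|A|}$.
\end{lemma}

\begin{proof}
For $z\in A$ let $p(z):=\prod_{y\in A\setminus z}|z-y|^{2/k}$. Fix
$A_0\subset A$ with $k$ points, including $x$. Apply \eqref{eq:OT} to
$U(w):=\frac2k\sum_{y\in A\setminus A_0}\log|w-y|$. Since $e^U$ grows like
$|w|^{2n-2}$, $Q$ is a polynomial of degree at most $2n-2$. We have
$e^U\le K^Cp(z)$ on the disc of radius $K^{-2}$ about any $z\in A$. Cauchy's
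estimates and the value of $Q(x)$ give
\begin{equation}\label{eq:peak}
|Q(z)|+|Q'(z)|\le K^Cp(z)\quad(z\in A),\qquad |Q(x)|\ge K^{-C}p(x).
\end{equation}

For $0\le j\le k-1$ and $B\subset A\setminus x$ with $|B|=k(n-1)+j$, write
$P_j(B):=P(B\cup(x,-1)^j)$. For $j\ge1$, consider the rational function
\[
F(w):=P\big(B\cup(x,-1)^{j-1}\cup(w,-1)\big).
\]
It satisfies $F(x)=P_j(B)$, it is $O(w^{-2n})$ at infinity, and its poles lie
in $B$. The pole at $z$ comes from the colourings in which $w$ and $z$ share a
colour $a$. Such a colouring contributes a term of $P_{j-1}(B\setminus z)$,
multiplied by $(w-z)^{-2}\prod_{c_y=a}(\frac{z-y}{w-y})^{2e_y}$, where $y$ runs
over the points other than $w$ and $z$. Summing over $a$ gives
\[
F(w)=\Big(\frac k{(w-z)^2}-\frac2{w-z}\sum_y\frac{e_y}{z-y}\Big)
P_{j-1}(B\setminus z)+O(1)\qquad(w\to z).
\]
The function $QF$ vanishes at infinity, so it is the sum of its principal
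parts. Evaluating at $x$ and using \eqref{eq:peak}, we find $z\in B$ with
\[
|P_j(B)|\le K^C\frac{p(z)}{p(x)}\,|P_{j-1}(B\setminus z)| .
\]
By \eqref{eq:fusion}, $|P_{k-1}(A\setminus x)|=(k-1)!\,|P(A)|\,p(x)^{-k}$. After
$k-1$ steps we obtain a set $Z$ with
$|P(A)|\le K^C|P(A\setminus Z)|\prod_{z\in Z}p(z)$. The lemma follows, because
\[
\prod_{z\in Z}p(z)=\big|\Delta(A)\Delta(Z)/\Delta(A\setminus Z)\big|^{2/k}.\qedhere
\]
\end{proof}

\subsection{Gluing}

\begin{lemma}\label{lem:glue}
Let $A\subset\{|z|<1\}$ and $B\subset\{|z|\ge1\}$ have cardinalities divisible
by $k$. Then
\[
\frac1{2\pi}\int_0^{2\pi}\log\Phi(e^{i\omega}A\cup B)\,d\omega
\ge\log\Phi(A)+\log\Phi(B).
\]
\end{lemma}

\begin{proof}
Let $|A|=kn$. A colouring with $n_a$ points of $A$ in colour $a$ contributes a
multiple of $t^{\sum n_a(n_a-1)}$ to $P(tA\cup B)$. This exponent is smallest
exactly when all $n_a=n$. So $t^{-kn(n-1)}P(tA\cup B)$ is a polynomial in $t$,
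with value $P(A)P(B)\prod_{b\in B}b^{2n}$ at $0$. Apply Jensen's inequality to
it. The factors $b^{2n}$ cancel against the Vandermonde factor in $\Phi$, since
the average of $\log|\Delta(e^{i\omega}A\cup B)|$ is
$\log|\Delta(A)\Delta(B)|+kn\sum_b\log|b|$.
\end{proof}

\subsection{Reminders on parafermions}
We recall the standard operator description of $\Phi$; see \cite{FrK,ZF,DL}.
Take $\alpha_1,\dots,\alpha_k\in\mathbb R^{k-1}$ with
$\alpha_a\cdot\alpha_b=2\delta_{ab}-2/k$. On the bosonic Fock space of the
lattice they generate, with vacuum $\Omega$ and vertex operators $V_\alpha$, set
\[
\psi^\pm(z):=\sum_aV_{\pm\alpha_a}(z)=\sum_s\psi^\pm_sz^{-s-h}.
\]
The mode $\psi_s^\pm$ lowers the level (the conformal weight) by $s$, and its
adjoint is $\psi^\mp_{-s}$. The product formula for vertex operators gives
\begin{equation}\label{eq:corr}
\Phi(Y)=|\langle\Omega,\psi^{e_1}(y_1)\cdots\psi^{e_n}(y_n)\Omega\rangle|
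\qquad\text{if }|y_1|>\dots>|y_n|>0 .
\end{equation}
Let $\cP$ be the space generated from $\Omega$ by the modes. It is the
orthogonal sum of finite-dimensional spaces $\cP^m_L$, indexed by the charge
$m\in\mathbb Z/k$ and the level $L\in k^{-1}\mathbb Z_{\ge0}$.

Let $\mathcal F_m$, $m\in\mathbb Z$, be the Fock spaces of one more boson, with
lowest vectors $\Omega_m$ of level $m^2/k$. The Frenkel--Kac construction,
applied to $k$ copies of the basic representation, identifies
$\bigoplus_m\cP^m\otimes\mathcal F_m$ with the unitary vacuum module of
$\widehat{\mathfrak{sl}}_2$ with central element $k$. The currents are
$J^\pm(z)=\psi^\pm(z)\otimes V_{\pm\sqrt{2/k}}(z)$ and a current $J^0$ acting on
the second factor. Their modes satisfy $(J_n^\pm)^*=J^\mp_{-n}$,
$(J^0_n)^*=J^0_{-n}$ and
\[
[J^0_j,J^\pm_n]=\pm2J^\pm_{j+n},\quad
[J^+_j,J^-_n]=J^0_{j+n}+kj\delta_{j,-n},\quad
[J^0_j,J^0_n]=2kj\delta_{j,-n}.
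\]
Moreover $J_0^0\Omega_m=2m\Omega_m$, $J_n^0\Omega_m=0$ for $n>0$, and
\begin{equation}\label{eq:boson}
V_{\pm\sqrt{2/k}}(z)\Omega_m=z^{\pm2m/k}\sum_{j\ge0}z^j\omega_j,\qquad
\sum_j\|\omega_j\|^2t^j=(1-t)^{-2/k}.
\end{equation}
The vector $\omega_j$ has level $(m\pm1)^2/k+j$, and $\|\omega_j\|\le1$ because
$k\ge2$. Finally, Sugawara's formula says that a unit vector $y$ of level $L'$
satisfies
\begin{equation}\label{eq:sugawara}
(k+2)L'=\tfrac14\|J_0^0y\|^2+\tfrac12\sum_\pm\|J_0^\pm y\|^2
+\sum_{n\ge1}\Big(\tfrac12\|J_n^0y\|^2+\sum_\pm\|J_n^\pm y\|^2\Big).
\end{equation}

\subsection{Cutting}

\begin{lemma}\label{lem:modes}
Let $x\in\cP^m_L$. There is a product
$O=\psi^{e_p}_{s_p}\cdots\psi^{e_1}_{s_1}$ with $p\le C(1+L)^{2/3}$,
$s_i\ge-C$ and $\sum s_i=L$, such that
$\|x\|\le C(L+3)^p\,|\langle\Omega,Ox\rangle|$.
\end{lemma}

\begin{proof}
We may assume $\|x\|=1$ and $0\le m<k$. Put $y:=x\otimes\Omega_m$, of level
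$L'=L+m^2/k$. Suppose that $n_0\ge1$ is such that
\begin{equation}\label{eq:high}
\|J_n^\pm y\|\le1\qquad\text{for all }n\ge n_0 .
\end{equation}
We show that $L\le Cn_0^3$. The commutation relations give
$\|J^\pm_{-n_0}y\|^2\le Cn_0$. Let $0\le l<n_0$ and $j:=l+n_0$. Since
$J_j^0y=0$, we have $J_j^0J^\pm_{-n_0}y=\pm2J_l^\pm y$ and
$J^0_jJ^\pm_ly=\pm2J^\pm_{l+j}y$. Hence
\[
2\|J_l^\pm y\|^2=|\langle J^\pm_{-n_0}y,\,J^0_{-j}J^\pm_ly\rangle|
\le C\sqrt{n_0}\,\big(4\|J^\pm_{l+j}y\|^2+2kj\|J^\pm_ly\|^2\big)^{1/2}.
\]
By \eqref{eq:high} this yields $\|J_l^\pm y\|\le Cn_0$. Modes with $n>L'$
annihilate $y$. So \eqref{eq:sugawara} gives $(k+2)L'\le Cn_0^3+2L'$, which
proves the claim.

Consequently, if $L$ exceeds a constant $L_1$, there are a sign and
$n\ge L^{1/3}/C+2$ with $\|J_n^\pm y\|>1$. By \eqref{eq:boson},
\[
J_n^\pm y=\sum_{j\ge0}\psi^\pm_{n+j+(1\pm2m)/k}\,x\otimes\omega_j .
\]
This sum is orthogonal and has at most $L+3$ non-zero terms. Thus
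$\|\psi_s^\pm x\|\ge(L+3)^{-1}$ for some $s\ge L^{1/3}/C$.

Repeating this step $O(L^{2/3})$ times brings the level below $L_1$. The spaces
of level at most $L_1$ are spanned by finitely many fixed monomials applied to
$\Omega$. The adjoint of one of these monomials completes the product $O$.
\end{proof}

For $\lambda>0$ define
$\Phi^\lambda(A):=\max_{A'\subset A}e^{-\lambda|A\setminus A'|}\Phi(A')$.

\begin{proposition}\label{prop:cut}
Let $A\cup B$ be $K$-regular, with $A\subset\{|z|\le e^{-2\eta}\}$,
$B\subset\{|z|\ge e^{2\eta}\}$ and $1/K\le\eta\le1$. For $\lambda\ge\log K$,
\[
\Phi(A\cup B)\le\exp(C\lambda^4\eta^{-3})\,\Phi^\lambda(A)\,\Phi^\lambda(B).
\]
\end{proposition}

\begin{proof}
By continuity we may assume that the points have distinct non-zero moduli. Let
$a_L\in\cP_L^{|A|}$ be the component of level $L$ of the radially ordered
product $\prod_{z\in A}\psi^+(z)\Omega$. Let $b_L\in\cP_L^{|A|}$ represent the
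functional $\langle\Omega,\prod_{z\in B}\psi^+(z)\,\cdot\,\rangle$. By
\eqref{eq:corr},
\begin{equation}\label{eq:sew}
\Phi(A\cup B)\le\sum_L\|a_L\|\,\|b_L\| .
\end{equation}

Apply Lemma \ref{lem:modes} to $a_L$. Write the $i$-th mode as
$\frac1{2\pi i}\oint w^{s_i+h-1}\psi^{e_i}(w)\,dw$ on the circle of radius
$t_i$, where $t_1<\dots<t_p$ are equally spaced in $[e^{-3\eta/2},e^{-\eta}]$.
The integrand is single-valued on the charge sector on which it acts. Since
$s_i\ge-C$ and $\sum s_i=L$, we have $\prod t_i^{s_i+h}\le C^pe^{-\eta L}$.
Hence
\[
\|a_L\|\le C(K+L)^{Cp}e^{-\eta L}\,\Phi(A\cup Y)
\]
for some signed family $Y$ with one point on each circle.

Next we make $Y$ positive. By \eqref{eq:fusion}, replacing a negative point by
$k-1$ coinciding positive points multiplies $\Phi$ by $(k-1)!$, if the factors
$|y_i-y_j|^{-2/k}$ inside the cluster are omitted. Spread each such cluster $w$
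into the points $w+jt$, $1\le j<k$. The maximum principle gives $t$ with
$|t|=(K+L)^{-C}$ for which $|P|$ does not decrease. For $C$ large, the factors
$|y_i-y_j|^{-2/k}$ inside clusters are at least one, and the product of the
others changes by a bounded factor. So $\Phi(A\cup Y)\le C\Phi(A\cup Y')$, where
$Y'$ is positive, $|Y'|\le kp$, and $A\cup Y'$ is $(K+L)^C$-regular.

Now delete the points of $Y'$ with Lemma \ref{lem:remove}. This costs a factor
$(K+L)^{Cp}$ and deletes at most $k^2p$ points of $A$. Therefore
\[
\|a_L\|\le C(K+L)^{Cp}e^{k^2p\lambda-\eta L}\Phi^\lambda(A)
\le\exp\big(C\lambda(1+L)^{3/4}-\eta L\big)\Phi^\lambda(A).
\]
For $b_L$, write $\langle\Omega,Ob_L\rangle=\langle O^*\Omega,b_L\rangle$ and
use decreasing radii in $[e^\eta,e^{3\eta/2}]$. Then
$\prod t_i^{-s_i+h}\le C^pe^{-\eta L}$, and the same argument gives the same
bound with $B$ in place of $A$. To sum \eqref{eq:sew}, use
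$C\lambda(1+L)^{3/4}\le\eta L/2+C'\lambda^4\eta^{-3}$.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Proof of Theorem \ref{th:clt}}
We use Theorem \ref{th:norm}, whose proof below is independent of this
subsection.

\subsubsection{The mean}
Leaving $v$ implicit, set
\[
b_N(\varphi,f):=\E X_N(f)-N\int f\,d\mu,\qquad b(\varphi,f):=-\nu\int f\,dd^cG .
\]
Since $dd^cG=\cS\mu-\Ric v-\frac q2\Ric\mu$, we have
$m_N(f)=N\int f\,d\mu+b(\varphi,f)$.

For small $|s|$, let $R(s)$ be the error term of Theorem \ref{th:norm} for the
background $(\varphi_s,v)$, where $\varphi_s:=\varphi+sf$. A subscript $s$
marks the corresponding objects. We have
$\frac d{ds}\int G_s\,d\mu_s=\int f\,dd^cG_s+\cS\int f\,d\mu_s$. It follows that
\begin{align*}
R'(s)&=-M\,b_N(\varphi_s,f)+\beta N\,b(\varphi_s,f),\\
R''(s)&=M^2\Var_sX_N(f)-MN\int\gamma_s\,d\mu_s+O(N).
\end{align*}
The inequality $D\ge0$ of Theorem \ref{th:stein} gives
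$R''(s)\ge M\,b_N(\varphi_s,\gamma_s)-CN$.

Suppose that $b_N=O(N^\alpha)$ uniformly on every bounded family, for some
$\alpha\in[0,1]$. This is trivially true for $\alpha=1$. Then
$R''\ge-CN^{1+\alpha}$, while $|R|\le CN^{1-c_0}$. Taylor's formula at
$s=\pm s_0$ gives
\[
|R'(0)|\le C\big(N^{1-c_0}/s_0+N^{1+\alpha}s_0\big).
\]
With $s_0=N^{-(\alpha+c_0)/2}$ we get $b_N=b+O(N^{(\alpha-c_0)/2})$, again
uniformly on every bounded family. So $\alpha$ may be replaced by
$\max(0,(\alpha-c_0)/2)$. After finitely many steps $\alpha=0$, and one more
step gives
\begin{equation}\label{eq:mean}
b_N=b+O(N^{-c_0/2})\qquad\text{uniformly on bounded families.}
\end{equation}

\subsubsection{The variance and the total variation bound}
Let $\mathcal L(t):=\log\E\exp\big(tX_N(f)-tN\int f\,d\mu\big)$. Tilting the law
by $e^{tX_N(f)}$ replaces $\varphi$ by $\varphi-tf/M$. So \eqref{eq:mean} gives,
uniformly for $|t|\le2$,
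\[
\mathcal L'(t)=b_N(\varphi-tf/M,f)+\frac{tN}M\int\gamma\,d\mu
=b(\varphi,f)+t\sigma_f^2+O(N^{-c_0/2}).
\]
Thus $\mathcal L$ is bounded on $[-2,2]$, and hence $\mathcal L'''$ is bounded
on $[-1,1]$. A difference quotient of $\mathcal L'$ with step $N^{-c_0/4}$ gives
\[
\Var X_N(f)=\mathcal L''(0)=\sigma_f^2+O(N^{-c_0/4}).
\]
The same bounds for $\gamma$ in place of $f$ give
$\E|\Gamma-\sigma_f^2|=O(1/N)$. Therefore $D=O(N^{-c_0/4})$, and Theorem
\ref{th:stein} yields $\TV(X,\sigma_f\mathcal N)=O(N^{-c_0/8})$. By
\eqref{eq:mean}, centering at $m_N(f)$ shifts the Gaussian by $O(N^{-c_0/2})$.
This proves Theorem \ref{th:clt} with $c=c_0/8$. \qed

\subsection{Proof of Theorem \ref{th:norm}}

\subsubsection{Splitting the weight}
Let $d(z,w):=|z-w|\,e^{-(\varphi_0(z)+\varphi_0(w))/2}\le1$ be the chordal
distance, and let $g:=-\log d\ge0$. We identify a configuration with its
counting measure. For a positive measure $\Xi$ of mass $N$, put
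\[
\cE_\mu(\Xi):=\iint_{z\ne w}g\,d(\Xi-N\mu)^{\otimes2}.
\]
The function $\varphi-2\int\log|\cdot-w|\,d\mu(w)$ is constant. Expanding the
square therefore gives
\begin{equation}\label{eq:expand}
\cE_\mu\Big(\sum_in_i\delta_{z_i}\Big)=-2\sum_{i<j}n_in_j\log|z_i-z_j|
+\sum_i\big(Nn_i\varphi-n_i^2\varphi_0\big)(z_i)-N^2I(\varphi),
\end{equation}
where $I(\varphi):=\int\varphi\,d\mu-\iint\log|z-w|\,d\mu\,d\mu$. The
differential of $I$ is $f\mapsto\int f\,d\mu$, so
$I(\varphi)-I(\varphi_0)=\frac12\int u\,d(\mu+\mu_0)$.

For a configuration $S$ and a positive measure $\kappa$ of mass $N-|S|$ with
bounded potential, define
\[
\cH_\mu(S,\kappa):=\cE_\mu(S+\kappa)+\tfrac12\sum_{z\in S}\log r(z),\qquad
\Phi_\mu(S):=\Phi(S)\prod_{z\in S}\rho(z)^{-h/2}.
\]
A M\"obius map $T$ multiplies $\Phi$ by $\prod|T'(z)|^{-h}$. Hence $\Phi_\mu$
can be computed in any M\"obius coordinate. For a configuration $\bx$ of $N$
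points, write $\cH_\mu(\bx):=\cH_\mu(\bx,0)$. By \eqref{eq:expand},
\begin{equation}\label{eq:w}
w_\mu(\bx):=\Phi_\mu(\bx)^2e^{-\beta\cH_\mu(\bx)}
=e^{\beta N^2I(\varphi)}|\Psi_N(\bx)|^2
\prod_i\big(e^{-\beta N\varphi}\rho^{-\cS/2}\big)(x_i),
\end{equation}
and consequently
\begin{equation}\label{eq:Z}
Z_N(\varphi,v)=e^{-\beta N^2I(\varphi)}\int w_\mu\,e^{X_N(G)}d\mu^{\otimes N}.
\end{equation}

We use the chart $z$ on one hemisphere and $1/z$ on the other. In each
variable, $w_\mu$ is the squared modulus of a holomorphic function times a
weight that varies by a bounded factor on discs of radius $1/N$. The sub-mean
inequality gives
\begin{equation}\label{eq:submean}
\sup_{x_i}w_\mu\le CN^2\int w_\mu\,d\mu(x_i).
\end{equation}

\subsubsection{Preliminary estimates}
The first lemma completes a partial configuration with clusters of $k$ points.

\begin{lemma}\label{lem:fill}
Let $S$ and $\kappa$ be as above, with $k$ dividing $|S|$. There is a
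configuration $\by\supset S$ of $N$ points with
\[
w_\mu(\by)\ge N^{-C(N-|S|)}\,\Phi_\mu(S)^2e^{-\beta\cH_\mu(S,\kappa)}.
\]
\end{lemma}

\begin{proof}
Let $N-|S|=kn$; we may assume $n\ge1$. Draw $y_1,\dots,y_n$ independently with
law $\kappa/(kn)$, and put $\Xi:=S+k\sum\delta_{y_j}$. The expectation of
$\cE_\mu(\Xi)$ is $\cE_\mu(S+\kappa)-\frac1n\iint g\,d\kappa\,d\kappa$. So we
can fix distinct $y_j\notin S$ with $\cE_\mu(\Xi)\le\cE_\mu(S+\kappa)$. After a
rotation of the sphere, all atoms of $\Xi=\sum n_i\delta_{z_i}$ have modulus at
most $N$.

Let $\by(t)$ consist of $S$ and the points $y_j+lt$, $1\le l\le k$. The function
$t^{-qnk(k-1)/2}\Psi_N(\by(t))$ is a polynomial in $t$. Since
$P(B\cup(y,+1)^k)=k!\,P(B)\prod_{b\in B}(y-b)^2$, its modulus at $0$ is at least
\[
\Phi(S)\prod_{i<j}|z_i-z_j|^{\beta n_in_j}.
\]
By the maximum principle the same bound holds at some $t$ with $|t|=1/N$.
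Insert it in \eqref{eq:w} and use \eqref{eq:expand}. The remaining factors are
at least $N^{-Cn}$, because $\nabla\varphi$ and $\rho$ are bounded and
$\varphi_0(y_j)\le C\log N$.
\end{proof}

Taking $S=\emptyset$, $\kappa=N\mu$ and using \eqref{eq:submean} in every
variable, we obtain
\begin{equation}\label{eq:lower}
\int w_\mu\,d\mu^{\otimes N}\ge N^{-CN}.
\end{equation}

For a signed measure $\Lambda$ of mass zero and finite energy, let
\[
\|\Lambda\|:=\Big(\iint g\,d\Lambda\,d\Lambda\Big)^{1/2}
=\sqrt{2\pi}\,\sup\Big\{\int f\,d\Lambda:\ \int|\nabla f|^2dA\le1\Big\}.
\]
Its \emph{field} is $E:=(2\pi)^{-1/2}\nabla\int g(\cdot,w)\,d\Lambda(w)$. It
satisfies $\int|E|^2=\|\Lambda\|^2$ and
$\int f\,d\Lambda=(2\pi)^{-1/2}\int E\cdot\nabla f$ for Lipschitz $f$. These
integrals are conformally invariant.

Put $\tau:=N^{-10}$. Let $S^\tau$ be obtained by spreading each $z\in S$
uniformly on the circle of radius $\tau\rho(z)^{-1/2}$ about $z$, in the chart
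of its hemisphere. This circle has self-energy
$\log\frac1\tau+\frac12\log r(z)+O(\tau)$. Suppose that the points of $S$ are at
mutual distances at least $N^{-3}/C$. Suppose also that $\kappa$ is the sum of a
measure of density $O(N)$ and of a measure supported at distance at least
$N^{-3}/C$ from $S$. Then the other terms of the energy change by $O(N^5\tau)$
in total, so
\begin{equation}\label{eq:smear}
\|S^\tau+\kappa-N\mu\|^2=\cH_\mu(S,\kappa)+|S|\log\tfrac1\tau+O(1).
\end{equation}
Multiplying the radii by factors $1+O(\varepsilon)$ adds an error
$O(\varepsilon N)$.

Call $\bx$ \emph{typical} for $\mu$ if $w_\mu(\bx)\ge N^{-C_0N}$ and the points
$0,\infty,x_1,\dots,x_N$ are at mutual chordal distances at least $N^{-3}$. Here
$C_0$ is a large constant. Under the probability measure proportional to
$w_\mu e^{X_N(G)}\mu^{\otimes N}$, the first condition fails with probability
$o(1)$ by \eqref{eq:lower}. The second fails with probability $O(N^{-2})$ by
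\eqref{eq:submean}. The same holds with $0$ in place of $G$.

Let $\bx$ be typical. Lemma \ref{lem:remove} gives $\Phi_\mu(S)\le N^{C|S|}$ for
all $S\subset\bx$, whence $\cH_\mu(\bx)\le CN\log N$. By \eqref{eq:smear} we also
have $\cH_\mu(\bx)\ge-CN\log N$. Thus
\begin{equation}\label{eq:typical}
\|\bx^\tau-N\mu\|^2\le CN\log N,\qquad \Phi_\mu(\bx)\ge N^{-CN}.
\end{equation}
In particular $X_N(G)=N\int G\,d\mu+O(\sqrt{N\log N})$ on typical
configurations. In view of \eqref{eq:Z}, it remains to prove that for any two
backgrounds in a bounded family,
\begin{equation}\label{eq:goal}
\int w_{\mu'}\,d\mu'^{\otimes N}\le e^{CN^{1-c_0}}\int w_\mu\,d\mu^{\otimes N}.
\end{equation}
Indeed, we can then compare $\mu$ with $\mu_0$ in both directions.

\subsubsection{Matching discs}
There is an absolute $A_0$ such that, for small $\delta$, the unit square
contains disjoint open discs of radii at least $\delta^{A_0}$ that leave
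uncovered an area at most $\delta$. To see this, fix a large integer $n$. At
stage $i$, inscribe a disc in each square of the grid of mesh $n^{-i}$ that
misses the earlier discs. Counting the squares that meet earlier circles shows
that the uncovered areas satisfy
\[
a_i\le\tfrac14a_{i-1}+C\sum_{1\le l<i}n^{l-i}a_{l-1}.
\]
By induction $a_i\le2^{-i}$, which proves the assertion.

Set $\varepsilon:=N^{-1/5}$, and define $\delta$ by $\delta^{A_0+5}=N^{-1/10}$.
In both charts, take the squares of the grid $\varepsilon\mathbb Z^2$ that lie
in the unit disc. Fill the square with centre $z_0$ with as many smaller squares
of side $\varepsilon^2\rho(z_0)^{-1/2}$ as a grid allows. This produces
$(1+O(\varepsilon))\pi\varepsilon^{-4}$ small squares, each of mass
$(1+O(\varepsilon))\varepsilon^4/\pi$. Do the same for $\mu'$, and discard
squares to make the two numbers equal. Pack every small square with the above
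pattern of discs.

We obtain discs $D_j$ for $\mu$ and $D_j'$ for $\mu'$, $1\le j\le J$. None
contains $0$ or $\infty$, and each family leaves uncovered a mass $O(\delta)$.
On each disc we use the coordinate $\zeta$ centred at its centre and dilated by
$\sqrt{N\rho(z_0)}$, or by its analogue for $\mu'$. Then both $D_j$ and $D'_j$
become $\{|\zeta|<\ell_j\}$, the measures $N\mu$ and $N\mu'$ have density
$(1+O(\varepsilon))/\pi$ there, and
\[
\delta^{-5}\le\ell_j\le N^{1/10},\qquad \sum_j\ell_j^2\le CN,\qquad
J\le C\delta^{10}N .
\]

For $\omega\in[0,2\pi)^J$, let $T_\omega:D_j'\to D_j$ be the map
$\zeta\mapsto e^{i\omega_j}\zeta$. Extend it outside the discs by a fixed Borel
map that sends the normalized restriction of $\mu'$ to $\mu$. Then
\begin{equation}\label{eq:push}
(T_\omega)_*\mu'\le(1+C\delta)\mu .
\end{equation}
From now on $\bx$ is a typical configuration for $\mu'$.

\subsubsection{The Coulomb part}
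Let $\Lambda:=\bx^\tau-N\mu'$, with field $E$. By \eqref{eq:typical} and the
pigeonhole principle, there is $t\in[1-2\delta,1-\delta]$ such that the annuli
$F_j:=\{t-\delta^2<|\zeta|/\ell_j<t\}\subset D_j'$ satisfy
\begin{equation}\label{eq:frames}
\sum_j\int_{F_j}|E|^2\le C\delta N\log N .
\end{equation}
Call $j$ \emph{good} if $\int_{F_j}|E|^2\le\ell_j^2$. By \eqref{eq:frames}, the
other discs have total $N\mu'$-mass $O(\delta N\log N)$. On good discs, let
$\theta$ equal $1$ for $|\zeta|/\ell_j\le t-\delta^2$ and decrease linearly in
$|\zeta|$ to $0$ across $F_j$. Let $\theta=0$ elsewhere.

Let $S_0$ be the set of points of $\bx$ whose circles lie in $\{\theta=1\}$.
Define $\hat\theta$ like $\theta$, with $t-2\delta^2$ in place of $t$. Then
$\int|\nabla\hat\theta|^2\le CJ\delta^{-2}$, so
\begin{equation}\label{eq:S0}
|S_0|\ge\int\hat\theta\,d\bx^\tau
\ge N\int\hat\theta\,d\mu'-C\|\Lambda\|\sqrt J/\delta\ge N-C\delta N\log N .
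\end{equation}

Fix $\omega$, and use $T_\omega$ to transfer to $D_j$ all objects on $D_j'$.
Cutting off the field and changing the background create the two charges
\[
e_1:=(2\pi)^{-1/2}E\cdot\nabla\theta,\qquad e_2:=\theta\,(N\mu'-N\mu).
\]
We move both to the rims $\{t<|\zeta|/\ell_j<1\}$, where $\theta=0$. Densities
below refer to the coordinate $\zeta$.

For $e_1$, put $b:=\delta^2\ell_j$ and cut $F_j$ into sectors of length
comparable to $b$. Spread the charge of each sector uniformly on a disc of
radius $b$ in the rim, within distance $Cb$ of the sector. Call the result
$e_1^*$. By the Cauchy--Schwarz inequality its density is at most
$Cb^{-2}\|E\|_{L^2(F_j)}\le C\ell_j/b^2\le C\delta$. Each sector and its disc lie
in a disc of radius $Cb$ inside $D_j$, and these larger discs have bounded
overlap. Poincar\'e's inequality on them gives
\[
\|e_1-e_1^*\|^2\le C\sum_j\int_{F_j}|E|^2\le C\delta N\log N .
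\]

For $e_2$, spread its total charge in $D_j$ uniformly on the rim. The result
$e_2^*$ has density $O(\varepsilon/\delta)$. Poincar\'e's inequality on the
discs $D_j$ gives
\[
\|e_2-e_2^*\|^2\le C(\varepsilon/\delta)^2\sum_j\ell_j^4
\le CN^{4/5}\delta^{-2}\le C\delta N .
\]

Now define
\[
\Xi:=\theta\,\bx^\tau+\big[(1-\theta)N\mu-e_1^*-e_2^*\big].
\]
The bracket is a positive measure, at most $2N\mu$. We have
\[
\Xi-N\mu=(\theta\Lambda-e_1)+(e_1-e_1^*)+(e_2-e_2^*).
\]
Moreover $\int f\,d(\theta\Lambda-e_1)=(2\pi)^{-1/2}\int\theta E\cdot\nabla f$.
So the first term has mass zero and norm at most $\|\Lambda\|$. It follows that
$\Xi$ has mass $N$ and, by \eqref{eq:typical},
\begin{equation}\label{eq:screen}
\|\Xi-N\mu\|^2\le\|\Lambda\|^2+C\sqrt\delta\,N\log N .
\end{equation}

\subsubsection{The parafermion part}
Delete the points of $\bx\setminus S_0$ with Lemma \ref{lem:remove}. By
\eqref{eq:S0}, this leaves $S_1\subset S_0$ with
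\[
N-|S_1|\le C\delta N\log N,\qquad
\Phi_{\mu'}(\bx)\le e^{C\delta N\log^2N}\Phi_{\mu'}(S_1).
\]
The points of $S_1$ lie in the discs $\{|\zeta|\le(1-\delta)\ell_j\}$. Detach
these discs one after the other, each from all the remaining points. For this
we use Proposition \ref{prop:cut} in the coordinate $e^{2\eta}\zeta/\ell_j$, with
$K=N^5$, $\eta=\delta/4$ and $\lambda=1/\delta$. Passing between $\Phi$ and
$\Phi_{\mu'}$ costs at most $N^C\le e^{\lambda/2}$ per deleted point. We obtain
$S\subset S_1$ with
\[
\Phi_{\mu'}(S_1)\le\exp\Big(CJ\delta^{-7}-\frac{|S_1\setminus S|}{2\delta}\Big)
\prod_j\Phi_{\mu'}(S\cap D_j').
\]
The left side is at least $N^{-CN}$ by \eqref{eq:typical}. The product is at
most $N^{CN}$, and $J\delta^{-7}\le C\delta^3N$. Hence each $|S\cap D_j'|$ is a
multiple of $k$, and
\begin{equation}\label{eq:S}
N-|S|\le n_1:=\lceil C\delta N\log N\rceil,\qquad
\prod_j\Phi_{\mu'}(S\cap D_j')\ge e^{-C\delta N\log^2N}\Phi_{\mu'}(\bx).
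\end{equation}

By M\"obius invariance,
$\Phi_\mu(T_\omega S\cap D_j)=e^{O(\varepsilon|S\cap D_j'|)}\Phi_{\mu'}(S\cap D_j')$.
Apply Lemma \ref{lem:glue} to each disc in turn. With \eqref{eq:S}, it shows
that the average of $\log\Phi_\mu(T_\omega S)$ over $\omega$ is at least
$\log\Phi_{\mu'}(\bx)-C\delta N\log^2N$. This lower bound is at least
$-CN\log N$, while $\log\Phi_\mu(T_\omega S)\le CN\log N$ for all $\omega$ by
Lemma \ref{lem:remove}. Markov's inequality therefore gives
\begin{equation}\label{eq:neutral}
\log\Phi_\mu(T_\omega S)\ge\log\Phi_{\mu'}(\bx)-C\delta N\log^2N-1
\end{equation}
on a set of $\omega$ of probability at least $1/(CN\log N)$.

\subsubsection{Completion of the proof}
Take such an $\omega$. Since $S\subset S_0$, the measure
$\kappa:=\Xi-(T_\omega)_*S^\tau$ is positive, and it has the form required in
\eqref{eq:smear}. The transferred circles have the radii prescribed for $\mu$,
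up to factors $1+O(\varepsilon)$. Use \eqref{eq:smear} for both backgrounds,
together with \eqref{eq:screen} and \eqref{eq:S}. This gives
\[
\cH_\mu(T_\omega S,\kappa)\le\cH_{\mu'}(\bx)+C\sqrt\delta\,N\log N .
\]

Let $w_\mu^\sharp(\by)$ be the maximum of $w_\mu$ over the configurations that
differ from $\by$ in at most $n_1$ coordinates. Lemma \ref{lem:fill} and
\eqref{eq:neutral} show that
$w_{\mu'}(\bx)\le e^{C\sqrt\delta N\log N}w_\mu^\sharp(T_\omega\bx)$ for these
$\omega$. Hence, for every typical $\bx$,
\[
w_{\mu'}(\bx)\le e^{C\sqrt\delta N\log N}
\int w_\mu^\sharp(T_\omega\bx)\,\frac{d\omega}{(2\pi)^J}.
\]
Integrate over the typical $\bx$, which carry at least half of the integral of
$w_{\mu'}$. By \eqref{eq:push} and \eqref{eq:submean}, for every $\omega$,
\[
\int w_\mu^\sharp(T_\omega\bx)\,d\mu'^{\otimes N}(\bx)
\le(1+C\delta)^N\binom N{n_1}(CN^2)^{n_1}\int w_\mu\,d\mu^{\otimes N}.
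\]
The total loss is $\exp(C\sqrt\delta\,N\log N)$. Since $\delta$ is a fixed
negative power of $N$, this proves \eqref{eq:goal} and Theorem \ref{th:norm}.
\qed

\end{document}
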